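\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\bS}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Frob}{\mathcal F\mathit{rob}}
\newcommand{\Loc}{\mathcal L\mathit{oc}}
\newcommand{\Holieb}{\mathcal H\mathit{olieb}}
\newcommand{\End}{\mathcal E\mathit{nd}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\OGC}{\mathsf{OGC}}
\newcommand{\MC}{\mathrm{MC}_\bullet}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\ot}{\otimes}
\newcommand{\hot}{\,\widehat\otimes\,}
\newcommand{\lon}{\longrightarrow}

\begin{document}

\title{On local homotopy Frobenius algebras}
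\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Poincar\'e duality makes the cohomology of an oriented manifold a Frobenius algebra. We prove that this structure lifts to local operations on cochains, in all genera, on every oriented smooth manifold of dimension at least two, and over $\Q$ on every oriented polyhedral rational homology manifold of dimension at least three. In the smooth case the involutive lifts are classified by Kontsevich's graph complex. On $\R^d$, $d\geq 2$, they form a space equivalent to the space of formality morphisms of the little $d$-disks operad, as predicted by Johnson-Freyd. In dimension one the complete obstruction is the Kontsevich--Shoikhet element, which defines quantizable Poisson structures.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Poincar\'e duality on the cochain level}
The cohomology of a closed oriented $d$-manifold $M$ is a Frobenius algebra. It has a commutative product of degree $0$ and a cocommutative coproduct $\Delta$ of degree $d$, the Gysin map of the diagonal, which satisfy
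$$
\Delta(ab)=\Delta(a)\,(1\ot b).
$$
The coproduct followed by the product is multiplication by the Euler class. When this composite is zero the algebra is called \emph{involutive}.

The product comes from a local operation on differential forms. The coproduct does not, since it turns forms into currents. It can be smoothed in a small neighbourhood of the diagonal, but then the relations hold only up to homotopy. A question which goes back to Sullivan \cite{Su}, see also \cite{Wil}, asks whether these homotopies and all the higher ones can be chosen coherently and locally.

Johnson-Freyd made the question precise \cite{JF1,JF2,JF3}. For the homotopies indexed by trees the answer is positive. For those indexed by all graphs he found a non-zero obstruction in dimension one, at two loops. For $d\geq2$ he conjectured in \cite{JF3} that the solutions on $\R^d$ describe the formality quasi-isomorphisms of the little disks operad $E_d$. Naef and Willwacher \cite{NW} have recently constructed homotopy Frobenius structures on the \emph{cohomology} of a manifold. To our knowledge, the existence of \emph{local} structures in all genera was open in every dimension $d\geq2$.

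Khoroshkin, Merkulov and Willwacher \cite{KMW} pointed out that Johnson-Freyd's two-loop graph also obstructs the quantization of Poisson structures in infinite dimensions. They imposed its vanishing on odd Lie bialgebras, and showed that the minimal resolution $\Holieb_{odd}^\diamond$ of the resulting properad is governed by the Kontsevich--Shoikhet element $\Upsilon_{KS}$ \cite{Sh}.

\subsection{Local operations and graph complexes}
We show that the obstruction occurs only in dimension one, and that there it equals $\Upsilon_{KS}$ to all loop orders. The results are as follows.

\begin{itemize}
\item[(i)] The Main Theorem (\S\ref{main}) determines the homotopy type of the properad of all local operations on the de Rham complex of an oriented manifold of dimension $d\geq2$. It implies that local homotopy Frobenius structures always exist, and that involutive ones exist exactly when the Euler class vanishes. It also gives a class of quantizable Poisson structures in infinite dimensions (\S\ref{poisson}).
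\item[(ii)] The involutive structures are classified by the cohomology of $M$ with coefficients in Kontsevich's graph complex $\GC_d$ (\S\ref{class}).
\item[(iii)] In Johnson-Freyd's lattice model of $\R^d$, $d\geq2$, the space of involutive structures over $\Q$ is equivalent to the space of formality morphisms of $E_d$. For $d=2$ its components form a torsor over the Grothendieck--Teichm\"uller group. For $d=1$ the defining equation becomes solvable when it is twisted by $\Upsilon_{KS}$ (\S\ref{lattice}).
\item[(iv)] For $d\geq3$ existence requires no smoothness. It holds for the rational singular chains of every oriented polyhedral rational homology manifold (\S\ref{homman}).
\end{itemize}

In (iii) formality is meant in the sense of rational homotopy theory, that is, for Hopf cooperads. We prove that the two spaces are non-empty torsors over the same group, so the equivalence depends on a choice of base points. We do not compare it with the quantization procedure proposed in \cite{JF3}.

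The idea behind (i) is to replace the minimal resolution of the Frobenius properad by a much larger one, spanned by graphs with undirected edges. It is a variant of the double Feynman transform \cite{GK}, and configuration space integrals are defined on it directly. These integrals and their vanishing properties are due to Kontsevich \cite{Ko1,Ko2}. Their use on curved manifolds follows \cite{AS,BC,CW,Id}, and the cut-off propagator follows \cite{Co}. The Euler class plays a similar role in the models of framed little disks \cite{KW}. For (ii)--(iv) we attach a Maurer--Cartan element of the oriented graph complex to every dg properad whose cohomology is the involutive Frobenius properad. This rests on the computations of \cite{MW,Wi1,Wi2}.

\subsection{Some notation}
The ground field $\K$ is $\Q$ or $\R$, and degrees are cohomological. A properad has components $\cP(m,n)$ with $m\geq1$ outputs and $n\geq1$ inputs. Properads need not have units, and morphisms need not preserve them. Accordingly the bar construction $B$ treats a unit as an ordinary operation; see \cite{MV} for bar constructions and convolution Lie algebras. The loop order of a connected graph is its first Betti number. A tadpole is an edge whose two ends coincide.

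We write $\Omega_k$ for the polynomial forms on the $k$-simplex. For a complete filtered $L_\infty$ algebra $\fg$, let $\MC(\fg)$ be the Kan complex of Maurer--Cartan (MC) elements of $\Omega_\bullet\hot\fg$. We use two standard facts \cite{Ge,DR,Be}.
\begin{itemize}
\item[(M1)] A filtered $L_\infty$ morphism which is a quasi-isomorphism on the graded pieces induces a weak equivalence. A filtered surjection of dg Lie algebras induces a Kan fibration.
\item[(M2)] The components of $\MC(\fg)$ are the gauge classes, and $\pi_{i+1}(\MC(\fg),0)\cong H^{-i}(\fg)$ for $i\geq0$.
\end{itemize}

\section{\bf Local homotopy Frobenius algebras}

\subsection{Frobenius properads}
Let $d\geq1$. Let $A$ be a commutative dg algebra and $e\in A^d$ a cocycle, with $e=0$ if $d$ is odd. The dg properad $\cF_d(A,e)$ has components $A\cdot\mu_{m,n}$, where $\mu_{m,n}$ has degree $d(m-1)$. To fix signs and compositions we write $\alpha\mu_{m,n}$ as the formal operation
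$$
\beta\longmapsto \int_z\alpha(z)\,\Delta(x_1,z)\cdots\Delta(x_m,z)\,\beta(z,\ldots,z).
$$
Here $\int_z$ is a symbol of degree $-d$, the symbol $\Delta(x,z)=(-1)^d\Delta(z,x)$ has degree $d$, and all symbols obey the Koszul sign rule. Compositions are computed by the rules
\begin{equation}\label{rules}
\int_z\Delta(x,z)f(z)=f(x),\qquad \Delta(z,z)=e(z).
\end{equation}
These rules are consistent. For even $d$ they involve no signs. For odd $d$ every cycle gives zero, and on forests they are the usual calculus of delta currents. The composition of $\alpha\mu$ and $\alpha'\mu$ along $k$ edges is $\pm\alpha\alpha'e^{k-1}\mu$.

The properad of involutive Frobenius algebras is $\cF_d:=\cF_d(\K,0)$. The properad of all Frobenius algebras is $\Frob_d:=\cF_d(\K[h],h)$, $|h|=d$, if $d$ is even, and $\Frob_d:=\cF_d$ if $d$ is odd. Units and counits are not part of either structure.

\subsection{Local operations on differential forms}
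Let $M$ be an oriented smooth $d$-manifold without boundary. Fix a complete Riemannian metric of positive injectivity radius; such a metric always exists \cite{MN}. Put $J=(0,1]$, with coordinate $\varepsilon$. Let $\Loc(M)(m,n)$ be the complex of continuous linear maps
$$
\Omega(M^n)\lon\Omega(J\times M^m)
$$
whose Schwartz kernel is supported, for some constant $C$, in
$$
Z_C=\{(\varepsilon,x_1,\ldots,x_{m+n}) : \operatorname{dist}(x_i,x_{m+n})\leq C\varepsilon\ \text{ for all } i\}.
$$
Such a map extends $\Omega(J)$-linearly to forms depending on further points of $M$, and composition makes $\Loc(M)$ a dg properad. A cocycle in it is a family of chain maps, constant up to specified homotopies, whose supports shrink to the diagonal as $\varepsilon\to0$. This is a version of the quasilocality of \cite{JF2}.

\subsubsection{\bf Lemma}\label{thom}
{\em The cohomology of $\Loc(M)(m,n)$ is the free $H(M)$-module on the Thom class $\mu_{m,n}$ of the diagonal, which has degree $d(m-1)$.}

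\begin{proof}
Kernels which are smooth in $\varepsilon$ and in the outputs, and distributional in the inputs, form a fine resolution of the constant sheaf on $Y=J\times M^{m+n}$. The set $Z_{C+1}$ is a neighbourhood of $Z_C$. So the cohomology in degree $k$ is $\varinjlim_C H^{k+dn}(Y,Y\setminus Z_C)$. Decreasing $\varepsilon$ preserves $Y\setminus Z_C$. We may therefore replace $J$ by $(0,\varepsilon_0]$, where $C\varepsilon_0$ is less than the injectivity radius. Then $Z_C$ is an oriented disk bundle of rank $d(m+n-1)$ over $(0,\varepsilon_0]\times M$, and the Thom isomorphism applies.
\end{proof}

\subsection{Homotopy Frobenius structures}
Let $\cP$ be a dg properad with distinguished classes $\mu_{m,n}\in H(\cP(m,n))$. An MC element of the convolution Lie algebra $\mathrm{Hom}_\bS(B\Frob_d,\cP)$ is the same as a morphism to $\cP$ from the bar-cobar resolution of $\Frob_d$. We call it \emph{normalized} if it sends each one-vertex graph $\mu_{m,n}$ to a representative of the class $\mu_{m,n}$.

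The \emph{size} of a graph in $B\Frob_d$ is $\sum_v(\mathrm{val}(v)-1)$ plus twice the total power of $h$. There are finitely many graphs of each size. The size is additive under grafting, and the bar differential lowers it by one. So the convolution algebra is complete for the filtration by size, and all completions below refer to this filtration.

The normalized elements make up a union of components $\Str(\cP)$ of the MC space. Replacing $\Frob_d$ by $\cF_d$ we obtain the space $\Str^\diamond(\cP)$ of involutive structures. By (M1), \emph{a quasi-isomorphism of properads which preserves the distinguished classes induces weak equivalences of both spaces}. A \emph{local homotopy Frobenius structure} on $M$ is a point of $\Str(\Loc(M))$.

\subsection{The lattice model}
Consider the cellular cochains of $\R^d$ for the decomposition into unit cubes. Let $\cQ_d(\K)(m,n)$ consist of the operations with $n$ inputs and $m$ outputs whose matrix coefficients vanish whenever two of the $m+n$ cells are further apart than some constant. This is the properad of \cite{JF1,JF3}. Its elements are cochains of $\R^{d(m+n)}$ supported within bounded distance of the diagonal. The Thom isomorphism therefore gives $H(\cQ_d(\K))=\cF_d$.

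\subsubsection{\bf Lemma}\label{compare}
{\em The properads $\cQ_d(\R)$ and $\Loc(\R^d)$ are connected by quasi-isomorphisms which preserve the Thom classes.}

\begin{proof}
Let $\cQ'$ be the properad of continuous operations on $\Omega(\R^d)$ whose kernels are supported within bounded distance of the diagonal. Evaluation at $\varepsilon=1$ is a morphism $\Loc(\R^d)\to\cQ'$. It is a quasi-isomorphism by the Thom isomorphism.

Let $I$ be integration over cells. It has a right inverse $W$ given by smooth Whitney forms. For $d=1$ choose a partition of unity $\phi_k$ with $\operatorname{supp}\phi_k\subset(k-1,k+1)$. Send the vertex $k$ to $\phi_k$ and the edge $[k,k+1]$ to $d\sum_{j>k}\phi_j$. For general $d$ take tensor powers. Since $IW=1$, the map $f\mapsto W^{\ot m}fI^{\ot n}$ is a morphism of properads $\cQ_d(\R)\to\cQ'$. It preserves the integral of a kernel across the diagonal, and so it sends Thom classes to Thom classes.
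\end{proof}

\section{\bf A model for the properad of local operations}

In this section $d\geq2$.

\subsection{A cut-off propagator}
Choose a global angular form $\psi$ on the unit sphere bundle of $TM$ \cite[\S11]{BT}. It has degree $d-1$ and fibre integral $1$, and $d\psi=-e$, where $e\in\Omega^d(M)$ represents the Euler class. After averaging we may assume that the antipodal map multiplies $\psi$ by $(-1)^d$. Then $e=0$ for odd $d$. For $d=2$ we take for $\psi$ the Levi-Civita connection form divided by $2\pi$.

Let $r>0$ be less than the injectivity radius. A pair of points at distance less than $r$ can be written uniquely as $(\exp_p(-v),\exp_p v)$ with $|v|<r/2$. Choose a smooth function $\rho$ which equals $-1$ near $0$ and vanishes on $[r/4,\infty)$, and put
$$
P=\rho(|v|/\varepsilon)\,\psi(v/|v|),\qquad K=dP.
$$
The form $P$ is smooth on the product of $J$ with the real blow-up of the diagonal of $M^2$. Its restriction to the boundary is $-\psi$. The form $K$ equals $e(p)$ near the diagonal, so it is smooth on $J\times M^2$. It is a Thom form of the diagonal, and
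\begin{equation}\label{diag}
K(z,z)=e(z).
\end{equation}
Exchanging the two points multiplies $P$ and $K$ by $(-1)^d$. As currents they satisfy $dP=K-\Delta$, where $\Delta$ is the delta current of the diagonal.

\subsection{A resolution by undirected graphs}
Consider connected graphs with at least one vertex, $m$ labelled output legs and $n$ labelled input legs. Tadpoles, multiple edges and all valences are allowed. Each vertex $v$ carries a form $\alpha_v\in\Omega(M)$, and each edge is marked \emph{short} or \emph{long}. If the outputs are attached at $a_1,\ldots,a_m$ and the inputs at $b_1,\ldots,b_n$, the graph stands for the formal expression
\begin{equation}\label{feyn}
\beta\longmapsto\Big(\prod_v\int_{z_v}\Big)\prod_v\alpha_v(z_v)\prod_{uv\ \mathrm{short}}P(z_u,z_v)\prod_{uv\ \mathrm{long}}K(z_u,z_v)\prod_{i=1}^mK(x_i,z_{a_i})\ \beta(z_{b_1},\ldots,z_{b_n}).
\end{equation}
For the moment $P$ and $K$ are symbols of degrees $d-1$ and $d$ with the symmetry stated above. Let $\cW(m,n)$ be the span of these expressions, taken multilinearly in the $\alpha_v$, up to renaming the vertices and up to the Koszul rule.

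Substitution of expressions makes $\cW$ a properad: an output glued to an input becomes a long edge. The differential acts on the $\alpha_v$ as usual, and on the symbols by
$$
dP=K-\Delta,\qquad dK=0,
$$
after which $\Delta$ is eliminated by (\ref{rules}). Thus a short edge is either made long or contracted, and contracting a tadpole inserts $e$. The substitution $P\mapsto0$, $K\mapsto\Delta$ defines a surjective morphism of dg properads
$$
\pi:\cW\lon\cF_d(\Omega(M),e).
$$

We can also read (\ref{feyn}) as an actual integral, with the convention $P(z,z)=0$. Let $V$ be the set of vertices. The integrand is smooth on the Axelrod--Singer compactification $C_V(M)$ of the configuration space \cite{AS}. Since the graph is connected, the integrand vanishes unless all the points are within a constant multiple of $\varepsilon$ of each other. So the integral converges and defines an element of $\Loc(M)(m,n)$. By Fubini's theorem we get a morphism of graded properads
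$$
\mathcal I:\cW\lon\Loc(M).
$$

\subsection{\bf Main Theorem}\label{main}
{\em For every oriented manifold $M$ of dimension $d\geq2$ the maps
$$
\Loc(M)\ \stackrel{\mathcal I}{\longleftarrow}\ \cW\ \stackrel{\pi}{\lon}\ \cF_d(\Omega(M),e)
$$
are quasi-isomorphisms of dg properads. They identify the Thom classes with the elements $\mu_{m,n}$.}

\begin{proof}
The graphs without edges span a subcomplex $\cW_0\subset\cW$, which $\pi$ maps isomorphically onto its target.

\smallskip
{\sc Claim I}: {\em The inclusion $\cW_0\subset\cW$ is a quasi-isomorphism. Hence so is $\pi$.}
\smallskip

Filter $\cW$ by the number of edges. This filtration is increasing, exhaustive and bounded below. Contraction of edges disappears in the associated graded complex. That complex is a sum over unmarked graphs $\Gamma$. The summand of $\Gamma$ consists of the $\mathrm{Aut}(\Gamma)$-coinvariants of a tensor product which contains, for every edge, the acyclic factor $\R P\to\R K$. So it is acyclic if $\Gamma$ has an edge.

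\smallskip
{\sc Claim II}: {\em The map $\mathcal I$ commutes with the differentials.}
\smallskip

Suppose that $\Gamma$ has a short tadpole, so that $\mathcal I(\Gamma)=0$. All terms of $d\Gamma$ contain this tadpole except for two, and the images of these two cancel by (\ref{diag}).

Suppose now that $\Gamma$ has no short tadpole, and apply Stokes' formula to the integration over $C_V(M)$. The differential of the integrand accounts for $d\beta$, for the $d\alpha_v$, and for the terms in which a short edge becomes long. It remains to identify the boundary terms with the contractions.

The faces of codimension one correspond to subsets $S\subset V$, $\#S\geq2$, of colliding points. Such a face fibres over $C_{V/S}(M)$. The fibre is the space of configurations of $S$ in the tangent space $T_zM$ at the point of collision, modulo translations and dilations. Let $\gamma$ be the graph on $S$ formed by the short edges with both ends in $S$. Each edge of $\gamma$ contributes $-\psi$, evaluated on its direction. All other factors are pulled back from the base. In particular a long edge with both ends in $S$ becomes a long tadpole.

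By Lemma~\ref{vanish} the fibre integral is zero unless $\gamma$ consists of two vertices and one edge. In that case the face contributes the term $-\Delta$ of $dP=K-\Delta$, that is, the contraction of this edge. We obtain in this way the contractions of all short edges which are not parallel to another short edge. The remaining contractions create a short tadpole, and are sent to zero by $\mathcal I$. This proves Claim II.

\smallskip
The kernel of the image of the one-vertex graph decorated by $\alpha$ is, up to sign,
$$
\alpha(y_n)\prod_{i=1}^mK(x_i,y_n)\prod_{j=1}^{n-1}\Delta(y_j,y_n).
$$
This is the product of $\alpha$ with a representative of the Thom class. By Lemma~\ref{thom} the restriction of $\mathcal I$ to $\cW_0$ is a quasi-isomorphism, and by Claim I so is $\mathcal I$.
\end{proof}

\subsubsection{\bf Corollary}\label{exist}
{\em Every oriented manifold of dimension $d\geq2$ has a local homotopy Frobenius structure whose underlying homotopy commutative algebra is $(\Omega(M),\wedge)$. It has an involutive one if and only if $[e]=0$ in $H^d(M;\R)$.}

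\begin{proof}
The map $h\mapsto e$ defines a morphism $\Frob_d\to\cF_d(\Omega(M),e)$. So $\Str(\Loc(M))$ is not empty.

Restriction to the bar construction of the operad $\{\K\mu_{1,n}\}$ is a surjection of convolution algebras, hence a fibration of MC spaces. Any two normalized MC elements of the target are gauge equivalent. Indeed, on a tree with $k\geq2$ vertices the obstruction lies in $H^{1-k}(\Loc(M)(1,n))=0$. So the restriction can be made equal to the wedge product.

The composite of the coproduct and the product in $H(\Loc(M))$ is $[e]\mu_{1,1}$. Thus $[e]=0$ is necessary for involutivity. Conversely, let $e=d\theta$, with $\theta=0$ for odd $d$. Then $\cF_d(\Omega(M\times[0,1]),d(s\theta))$ maps quasi-isomorphically to both $\cF_d(\Omega(M),e)$ and $\cF_d(\Omega(M),0)$, and the latter contains $\cF_d$.
\end{proof}

\subsection{Quantizable Poisson structures in infinite dimensions}\label{poisson}
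Let $\Holieb_d^+$ be the dg properad dual to $B\cF_d$. It is the completed free properad on corollas of degree $1-d(m-1)$, $m,n\geq1$. Its differential $\delta$ splits a vertex into two vertices joined by one edge. Setting the $(1,1)$-corolla to zero and omitting the completion gives the properad $\Holieb_d$ of homotopy Lie bialgebras. Its representations are the formal $(d-1)$-shifted Poisson structures vanishing at the origin, and $\Holieb_1=\Holieb_{odd}$.

The generators of $\Holieb^\diamond_{odd}$ carry in addition a weight $a\geq0$, with $m+n+a\geq3$. Its differential is given by
$$
\Upsilon_{KS}^\hbar=(\bullet\!\to\!\bullet)+\hbar\Upsilon_4+\hbar^2\Upsilon_6+\cdots,
$$
where $\Upsilon_{2k+2}$ has loop order $2k$ and lowers the total weight by $k$. Its representations are the quantizable Poisson structures \cite[\S3]{KMW}. Examples in infinite dimensions were asked for in \cite[\S3.4]{KMW}.

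\subsubsection{\bf Corollary}
{\em Let $M$ be oriented of dimension $d\geq2$, and let $V$ be a representation of $\Holieb_{d+1}$ of any dimension. There is a morphism $\Holieb^\diamond_{odd}\to\Loc(M)\ot\End_V$ whose bracket and cobracket are homotopic to those of $V$ tensored with $\mu_{1,2}$ and $\mu_{2,1}$. Thus for each $\varepsilon$ the space $\Omega(M)\ot V$ carries a quantizable Poisson structure, tensor powers of $\Omega(M)$ being completed.}

\begin{proof}
Let $p_{m,n}$ be the operations of $V$. Send the generators of weight zero to $\mu_{m,n}\ot p_{m,n}$ in $\cF_d(\Omega(M),e)\ot\End_V$, and the other generators to zero. On a generator of weight zero the differential involves only trees, and the equation to be checked is the one satisfied by the $p_{m,n}$. Each term in the differential of a generator of positive weight has either a vertex of positive weight or at least two loops. It is sent to zero because $e^2=0$.

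The differential of a generator involves only generators with smaller $m+n+4a$. So this morphism lifts, by induction, along the surjective quasi-isomorphism $\pi\ot1$. Now apply $\mathcal I\ot1$.
\end{proof}

\section{\bf Classification by graph complexes}

\subsection{Oriented graph complexes}
Let $d\geq1$. Let $\OGC_{d+1}$ be the complete dg Lie algebra of connected directed graphs without directed cycles, of loop order $g\geq1$. A graph with $v$ vertices has degree $v-1-dg$, and the differential $\delta$ is the bracket with $\bullet\!\to\!\bullet$. Let $\GC_d$ be Kontsevich's complex of connected undirected graphs with at least bivalent vertices, tadpoles included.

The algebra $\OGC_{d+1}$ acts on $\Holieb^+_d$ by derivations: a graph is inserted into a corolla, and the legs are attached in all ways which leave every vertex with an input and an output. Hence, for every dg properad $\cP$, it acts on
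$$
\fg(\cP):=\mathrm{Hom}_\bS(B\cF_d,\cP)=\prod_{m,n\geq1}\big(\Holieb^+_d(m,n)\hot\cP(m,n)\big)^{\bS_m\times\bS_n}.
$$
The size of a graph in $\OGC_{d+1}$ is the amount by which its insertion raises the size. Let $\iota\in\fg(\cF_d)$ be the MC element given by the identity of $\cF_d$; it is the sum of all corollas. We use the following known results.

\begin{itemize}
\item[(G1)] There is an isomorphism $H(\OGC_{d+1})\cong H(\GC_d)$ preserving the loop order \cite{Wi2}, and the two dg Lie algebras are quasi-isomorphic \cite{MWW}. The group $H^1(\OGC_2)$ is one-dimensional and is spanned by $\Upsilon_4$.
\item[(G2)] In loop order one, $H(\GC_d)$ has one class in each degree $j-d$ with $j\geq1$, $j\equiv2d+1\bmod4$. In loop order $g\geq2$ its classes are represented by at least trivalent graphs, and so have degree at most $-3-(d-3)g$. For $d=2$ one has $H^0=\mathfrak{grt}_1$, and the only class of negative degree is the one with $j=1$ \cite{Wi1}.
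\item[(G3)] The map $x\mapsto x\cdot\iota$ from $\OGC_{d+1}$ to $(\fg(\cF_d),\delta+[\iota,-])[1]$ is a quasi-isomorphism in each loop order $g\geq1$ \cite[Theorem 1.2.1]{MW}. In these loop orders the target is the complex of derivations of $\Holieb_d^+$.
\end{itemize}

\subsection{The MC element of a properad}
Let $\cP$ be a dg properad with a given isomorphism $H(\cP)\cong\cF_d$, and let $A$ be a non-negatively graded commutative dg algebra. Put $\fh(\cP)=\OGC_{d+1}\ltimes\fg(\cP)$. An MC element of $A\hot\fh(\cP)$ is a pair $(\Upsilon,\Phi)$. Here $\Upsilon$ is an MC element of $A\hot\OGC_{d+1}$, and $\Phi$ solves the MC equation in $A\hot\fg(\cP)$ with the differential twisted by $\Upsilon$. Let $\cX_A(\cP)$ be the space of such pairs with $\Phi$ normalized. We omit $A$ when $A=\K$.

\subsubsection{\bf Proposition}\label{contr}
{\em The space $\cX_A(\cP)$ is contractible. In particular it is not empty.}

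\begin{proof}
Let $\nu$ be the number of vertices on $\fg(\cP)$, and the number of vertices minus one on $\OGC_{d+1}$. The bracket is additive in $\nu$, and $\delta$ raises $\nu$ by one. A graph of loop order $g$ in $\fh(\cF_d)$ has degree $\nu-dg$.

Choose an equivariant contraction of $\cP$ onto $H(\cP)$, and treat $\delta$ as a perturbation. Homotopy transfer gives a complete $L_\infty$ structure on $\fh(\cF_d)$, which by (M1) we may use in place of $\fh(\cP)$. The part of the $k$-ary operation which involves $\delta$ exactly $j$ times has degree $2-k$ and raises $\nu$ by $j$. It therefore raises the loop order by $(j+k-2)/d$. So the only parts which preserve the loop order are $\delta$ and the bracket of $\fh(\cF_d)$.

Let $x=\sum_g x_g$ be a normalized MC element with coefficients in $R=A\ot\Omega_l$, decomposed by loop order. In loop order zero every graph has degree $\nu\geq1$. So $x_0$ is a sum of corollas with coefficients in $R^0$. These coefficients are closed, and normalization forces $x_0=\iota$. This does solve the equation in loop order zero.

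In loop order $g\geq1$ the equation reads
$$
(d_R+\delta+[\iota,-])\,x_g=y_g,
$$
where $y_g$ is determined by $x_0,\ldots,x_{g-1}$. By the Bianchi identity, $y_g$ is a cocycle if the previous equations hold. The complex in which we solve this equation is the completed tensor product of $R$ with the cone of the map in (G3). That cone is the dual of an acyclic chain complex of graphs, so it has a continuous contraction.

Hence $x_g$ always exists. Moreover the space of solutions up to order $g$ is a principal bundle over the space of solutions up to order $g-1$, and its structure group is a contractible simplicial vector space. The limit of this tower is contractible.
\end{proof}

In particular $\cP$ determines an MC element $\Upsilon_\cP\in\OGC_{d+1}$, uniquely up to gauge equivalence.

\subsubsection{\bf Corollary}\label{torsor}
{\em The space $\Str^\diamond(A\ot\cP)$ is equivalent to the space of paths from $\Upsilon_\cP$ to $0$ in $\MC(A\hot\OGC_{d+1})$.}

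\begin{proof}
It is the fibre over $0$ of the Kan fibration $\cX_A(\cP)\to\MC(A\hot\OGC_{d+1})$, whose total space is contractible.
\end{proof}

\subsubsection{\bf Remark}
One gets an equivalent space $\Str^\diamond(A\ot\cP)$ from the reduced bar construction, which omits $\mu_{1,1}$. By the tower above it suffices to see that, in positive loop order, the graphs with at least one $(1,1)$-vertex form an acyclic complex for $\delta+[\iota,-]$. Filter by the number of other vertices. On each edge or leg, the strings of $k\geq1$ vertices of type $(1,1)$ then form the acyclic complex $\K\xrightarrow{\ \cong\ }\K\xrightarrow{\ 0\ }\K\xrightarrow{\ \cong\ }\cdots$.

\subsection{\bf Theorem}\label{class}
{\em Let $M$ be oriented of dimension $d\geq2$, with $[e]=0$. Then $\Str^\diamond(\Loc(M))$ is equivalent to the loop space of $\MC(\Omega(M)\hot\OGC_{d+1})$. In particular
$$
\pi_i\,\Str^\diamond(\Loc(M))\ \cong\ \bigoplus_{k=0}^dH^k(M)\hot H^{-i-k}(\GC_d),\qquad i\geq0 .
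$$}

\begin{proof}
By the Main Theorem and the proof of Corollary~\ref{exist} we may replace $\Loc(M)$ by $\Omega(M)\ot\cF_d$. Apply Corollary~\ref{torsor} to $\cP=\cF_d$, for which $\Upsilon_\cP=0$. Then use (M2) and (G1).
\end{proof}

For connected $M$, (G2) makes the set of homotopy classes explicit. For $d=2$ it is $\mathfrak{grt}_1\oplus H^1(M)$. For $d=3$ it is $\R\oplus H^3(M)\hot H^{-3}(\GC_3)$, the last factor being the cohomology of trivalent graphs. For $d\geq4$ it is the sum of the groups $H^{d-j}(M)$ with $j\geq1$, $j\equiv2d+1\bmod4$.

\subsection{The lattice and the little disks operad}\label{lattice}
For $d\geq2$ let $\mathrm{Form}(E_d)$ be the derived space of maps of Hopf cooperads from $H(E_d;\Q)$ to a Sullivan model of $E_d$ which induce the identity on cohomology. This space is not empty \cite{Fr,FW1}. It is a homotopy torsor over the group of homotopy automorphisms of the rationalization of $E_d$ which act trivially on cohomology. By \cite{FW2} that group is the loop group $G_d$ of $\MC(\GC_d)$.

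\subsubsection{\bf Theorem}
{\em
\begin{itemize}
\item[(a)] For $d\geq2$ the space $\Str^\diamond(\cQ_d(\Q))$ is a non-empty homotopy torsor over $G_d$. Hence it is equivalent to $\mathrm{Form}(E_d)$. For $d=2$ its components form a $\mathrm{GRT}_1(\Q)$-torsor, and each component is a $K(\Q,1)$.
\item[(b)] For $d=1$ the MC element of $\cQ_1(\Q)$ is gauge equivalent to $\Upsilon_{KS}^\hbar-(\bullet\!\to\!\bullet)$ for a unique $\hbar\in\Q$, and $\hbar\neq0$. Thus the equation for a homotopy Frobenius structure on the line has a solution to all loop orders once $\delta$ is replaced by the action of $\Upsilon^\hbar_{KS}$.
\end{itemize}}

\begin{proof}
Let $\Upsilon$ be the MC element of $\cQ_d(\Q)$. By Proposition~\ref{contr} it is also the MC element of $\cQ_d(\R)$.

(a) By Lemma~\ref{compare} and Corollaries~\ref{exist} and~\ref{torsor}, $\Upsilon$ is gauge trivial over $\R$. So
$$
\Upsilon=-\frac{e^{\mathrm{ad}\,x}-1}{\mathrm{ad}\,x}\,\delta x
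$$
for some real $x$ of degree zero. This formula shows that the component of $\Upsilon$ of lowest loop order is exact. It is then exact over $\Q$, and a rational gauge transformation removes it. Repeating this step we see that $\Upsilon$ is gauge trivial over $\Q$. The assertions now follow from Corollary~\ref{torsor}, (G1) and (G2).

(b) By (G1) we can make $\Upsilon$ vanish in loop order one and equal $\hbar\Upsilon_4$ in loop order two, for a unique $\hbar$. If two MC elements agree below loop order $g>2$, their difference in loop order $g$ is a cocycle of degree one. It is exact by (G1), and can be gauged away. This proves the equivalence. If $\hbar$ were zero, $\Str^\diamond(\cQ_1(\Q))$ would be non-empty. But the main theorem of \cite{JF1} states that there is no quasilocal properadic homotopy Frobenius structure on the chains of $\R$.
\end{proof}

By Lemma~\ref{compare}, the hypothesis $d\geq2$ in the Main Theorem cannot be dropped.

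\section{\bf Rational homology manifolds}

\subsection{Local operations on singular chains}
Let $X$ be an oriented rational homology $d$-manifold which is homeomorphic to a locally finite polyhedron. Let $C$ be its complex of rational singular chains. A linear map $f:C^{\ot m}\to C^{\ot n}$ is \emph{local} if the following holds. Let $\sigma^k=(\sigma^k_1,\ldots,\sigma^k_m)$ be a sequence of tuples of simplices of fixed dimensions, such that the images of the $\sigma^k_i$ converge to points $x_i$. Suppose that a tuple $\tau^k$ occurs in $f(\sigma^k)$ for each $k$. Then $x_1=\cdots=x_m$, and all the simplices of $\tau^k$ converge to this point.

Local maps are closed under the differential and under composition along connected graphs. We denote their complex by $\cS(X)(m,n)$, counting inputs and outputs as for the transposed operations on cochains.

The maps which vanish eventually along every such sequence $\sigma^k$ form a dg ideal. Equivalently, in each degree they vanish on the tuples which are small with respect to some open cover of $X^m$. Let $\cL(X)$ be the quotient. It is contravariant for open embeddings, because a local map sends sufficiently small simplices of an open set into that set.

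\subsubsection{\bf Lemma}\label{sing}
{\em The map $\cS(X)\to\cL(X)$ is a quasi-isomorphism. The presheaf $U\mapsto\cL(U)(m,n)$ is quasi-isomorphic to a complex of flabby sheaves, and its cohomology on $U$ is the free $H(U)$-module on a Thom class $\mu_{m,n}$. If $U$ is contractible, then $H(\cL(U))=\cF_d$.}

\begin{proof}
By subdivision, the cochains on $C^{\ot m}$ with values in a vector space which vanish on small tuples form an acyclic complex. The complex $C^{\ot n}$ is the sum of its homology and a contractible complex. So the ideal is acyclic.

Compose the operations on $U$ with the augmentation $C^{\ot n}\to\Q$. This maps $\cL(U)(m,n)$ onto the complex of sheafified cochains on $U^m$ supported on the diagonal. We claim that it is a quasi-isomorphism. The filtration by the dimension of the argument $\sigma$ is complete, and on its graded pieces only the differential of $C^{\ot n}$ remains. Nearby points of a polyhedron can be joined by a path which depends continuously on them and is constant when they coincide. Coning the values $f(\sigma)$ along these paths to the first vertex of $\sigma_1$ is possible for small $\sigma$, and it preserves locality. It gives the required contraction.

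Sheafified singular cochains form a flabby resolution of $\Q$ \cite{Br}. So we obtain the cohomology of $U^m$ with supports in the diagonal. By Poincar\'e duality for $U^m$ and $U$, it is $H^{\bullet-d(m-1)}(U)$.

To compute a composition along one edge, apply the augmentation to all other values. The first operation can then be represented by the cap product with the Thom cocycle, followed by a projection. So the composite is the cup product of two Thom classes, which is the Thom class of the smaller diagonal. For contractible $U$, compositions along several edges vanish for degree reasons.
\end{proof}

\subsection{A characteristic class}
Let $\mathcal D$ be the category of contractible spaces $X$ as above and orientation preserving open embeddings. For each simplex $U_0\to\cdots\to U_k$ of its nerve $N\mathcal D$ choose a $k$-simplex of $\cX(\cL(U_0))$, compatibly with faces, degeneracies and restriction. By Proposition~\ref{contr} and induction on skeleta, such a choice exists and is unique up to homotopy. Projecting, we obtain a map
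$$
\Upsilon:N\mathcal D\lon\MC(\OGC_{d+1}).
$$
By (G2) its one-loop part defines classes $c_j\in H^{d+1-j}(N\mathcal D)$, where $j\geq1$ and $j\equiv2d+1\bmod4$.

Reversing the orientation of $U$ does not change $\cL(U)$, but it multiplies $\mu_{m,n}$ by $(-1)^{m-1}$. The corresponding automorphism of $\Holieb_d^+$ multiplies a graph with $m$ outputs and $g$ loops by $(-1)^{m-1+g}$. It is therefore compatible with the automorphism $(-1)^g$ of $\OGC_{d+1}$. Hence \emph{reversal of orientation sends $c_j$ to $-c_j$}.

Suppose that $X$ is covered by contractible open sets, and that the intersection of any two is a union of members of the cover. Then the nerve of the poset of these sets is equivalent to $X$, compatibly with inclusions of covers \cite{DI}. Using all contractible open sets we get classes $c_j(X)\in H^{d+1-j}(X)$, which are compatible with restriction to open subsets.

A reflection is used in \cite{FW1} to remove a one-loop obstruction. The next proof uses a reflection along a gradient flow.

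\subsubsection{\bf Lemma}\label{loops}
{\em One has $c_j(X)=0$ for $j>1$.}

\begin{proof}
Triangulate $X$, and let $X^\circ$ be the complement of the vertices. The local cohomology at a point is concentrated in degree $d$. So $H^k(X)\to H^k(X^\circ)$ is injective for $k<d$, and it suffices to show that $c_j(X^\circ)=0$.

Assign distinct real numbers $w_v$ to the vertices. In barycentric coordinates $\lambda_v$ consider the function $f=\sum w_v\lambda_v$ and the flow
$$
\lambda_v\longmapsto e^{tw_v}\lambda_v\Big/\sum_u e^{tw_u}\lambda_u .
$$
The function $f$ increases strictly along the trajectories in $X^\circ$. A \emph{box} is an open set $U\cong I\times Y$ in $X^\circ$, where $I$ is an open interval, the first projection is $f$, the sets $I\times\{y\}$ are segments of trajectories, and the space $Y$ of these segments is contractible. The levels of $f$ are polyhedra, so the boxes form a basis $\mathcal B$ of the topology of $X^\circ$.

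An inclusion of boxes induces an inclusion of the intervals and an open embedding of the spaces of segments. So $U\mapsto\R\times Y$ is a functor $T:\mathcal B\to\mathcal D$. The inclusions $I\times Y\subset\R\times Y$ form a natural transformation from the tautological functor to $T$. Hence $c_j(X^\circ)=T^*c_j$. The reflection of $\R$ is a natural isomorphism between $T$ and $T$ with the orientation reversed. Thus $T^*c_j=-T^*c_j$.
\end{proof}

\subsection{\bf Theorem}\label{homman}
{\em Let $X$ be an oriented polyhedral rational homology manifold of dimension $d\geq3$. Then $\Str(\cS(X))$ is not empty. That is, the rational singular chains of $X$ carry a local homotopy Frobenius structure.}

\begin{proof}
Triangulate $X$. The nerve of the poset of open stars of simplices is the barycentric subdivision of $X$. Let $A$ be its algebra of piecewise polynomial forms, which vanishes in degrees above $d$. Let $\cP$ be the properad of compatible families of elements of $\Omega_k\ot\cL(U_0)$, indexed by the simplices $U_0\subset\cdots\subset U_k$ of the nerve. It is $A$-linear, and it computes the homotopy limit of $\cL$ over the stars. By Lemma~\ref{sing} and descent for flabby sheaves, $\cS(X)\to\cP$ is a quasi-isomorphism. So it suffices to find a point of $\Str(\cP)$.

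The simplices chosen in the definition of $\Upsilon$ assemble to a normalized MC element $(\Upsilon,\Phi)$ of $(A\hot\OGC_{d+1})\ltimes\fg(\cP)$.

For even $d$ let $D\in\OGC_{d+1}$ be the graph with two vertices and two parallel edges, scaled so that it acts as the transpose of the contraction of a double edge. It is a cocycle, because the bar differential of $\Frob_d$ squares to zero and the action is faithful. It is not exact, because no one-loop graph has fewer vertices. So it represents the class $j=1$. By Lemma~\ref{loops}, the one-loop part of $\Upsilon$ is cohomologous to $eD$ for some $e\in A^d$. For odd $d$ it is exact, and we put $e=0$ and $D=0$. In both cases $eD$ is an MC element, since $e^2=0$.

By (G2), the cohomology of $A\hot\OGC_{d+1}$ in loop order $g\geq2$ lies in degrees at most
$$
d-3-(d-3)g\leq0 .
$$
So there is no obstruction to gauging $\Upsilon$ to $eD$, one loop order at a time. Applying the same gauge transformation to $\Phi$, we may assume that $\Upsilon=eD$.

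The operator $\delta+eD$ is the transpose of the differential in the bar construction of $\cF_d(A,e)$ over $A$. Indeed, contracting two parallel edges produces $e$, and contracting more produces zero. Thus $\Phi$ is an $A$-linear twisting morphism from this bar construction to $\cP$. Its composite with the map of bar constructions induced by $\Frob_d\to\cF_d(A,e)$, $h\mapsto e$, is a point of $\Str(\cP)$.
\end{proof}

\appendix
\section{}

The following lemma is a fibrewise form of Kontsevich's vanishing lemmas \cite{Ko1,Ko2}. Let $\gamma$ be a graph without tadpoles on a set $S$ with $\#S\geq2$. Consider the bundle over $M$ whose fibre is the compactified space of injections $S\to T_zM$ modulo translations and dilations. The fibre has dimension $d\,\#S-d-1$. Let $\omega_\gamma\in\Omega(M)$ be the fibre integral of the product, over the edges of $\gamma$, of the form $\psi$ evaluated on the direction of the edge.

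\subsection{\bf Lemma}\label{vanish}
{\em If $d\geq2$, then $\omega_\gamma=0$ unless $\gamma$ consists of two vertices and one edge.}

\begin{proof}
If $\gamma$ is disconnected, translate one component. If $\gamma$ has a univalent vertex and $\#S\geq3$, move this vertex along the ray from its neighbour. Either motion fixes the directions of all edges, and generically it is not a combination of a global translation and a dilation. So the integrand has a non-zero vertical vector in its kernel, and $\omega_\gamma=0$.

Suppose that $\gamma$ has a bivalent vertex $x$, with neighbours $y$ and $y'$ which may coincide. Direct the two edges as $y\to x\to y'$. The involution $x\mapsto y+y'-x$ exchanges the two edge vectors. It multiplies the integrand by $(-1)^{d-1}$ and the orientation by $(-1)^d$. Hence $\omega_\gamma=0$.

There remains the case in which all vertices are at least trivalent. Then $\gamma$ has at least $\frac32\#S$ edges, and
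$$
\deg\omega_\gamma\ \geq\ \tfrac32(d-1)\#S-(d\,\#S-d-1)\ =\ d+1+\tfrac12(d-3)\#S .
$$
For $d\geq3$ this exceeds the dimension of $M$.

For $d=2$ choose an orthonormal frame whose connection form vanishes at the given point $z$. Over that point $\psi=d\varphi/2\pi$, where $\varphi$ is the angle of the edge. If $\#S=2$, the integrand vanishes because there are several edges. If $\#S\geq3$, the integral of any product of $2\#S-3$ such forms over the configuration space of the plane modulo translations and dilations is zero \cite[\S6.6]{Ko2}.
\end{proof}

For $d=1$ one has $\psi=\pm\frac12$, and the graph with two vertices and $2j+1$ edges has $\omega_\gamma=4^{-j}$. These are the weights of the Moyal bracket, and this is the point at which the proof of the Main Theorem fails on the line.

\end{document}
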